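# Elasticity of tethered and other convex phantom networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compare a phantom network of non-Gaussian springs, at finite temperature, with the resistor network of the same topology. The spring energy is any convex function of the bond vector that is isotropic and grows at least quadratically. Inextensible tethers are included. We prove that the elastic free energy lies between two constant multiples of the electrical power as long as no bond is overloaded. The constants depend on the topology only through the maximal coordination number. For percolation networks at small stretch, the tension and the shear modulus therefore vanish with the conductivity exponent. For every isotropic convex spring we also bound the mean square displacement of an atom by its resistance to the boundary. This proves the convex case of the Brascamp–Lieb–Lebowitz localization conjecture, including the hammock potential.

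## I. Introduction

In a phantom network, atoms interact only through the bonds that join them. De Gennes [1] proposed that near the gel point the shear modulus, $\mu\sim(p-p_c)^f$, behaves like the conductivity, $\Sigma\sim(p-p_c)^t$. Farago and Kantor [2] made this exact for Gaussian springs, where the stress tensor equals the conductivity tensor for every topology. They also treated a weak quartic term to first order. Simulations [3] and a renormalization group calculation [4] indicate that $f=t$ holds much more generally. The simulations used *tethers*, whose energy is zero below a maximal length and infinite above it. A tether is not a small perturbation of a Gaussian spring, and its stiffness is entirely entropic.

Rigorous work on non-Gaussian networks mostly concerns scalar displacements, or random surfaces. Brascamp, Lieb and Lebowitz [5] proved that fluctuations on $\mathbb Z^d$, $d\ge3$, are bounded when $V''\ge c>0$. They conjectured the same for general potentials. Uniform convexity also gives a positive stiffness [6]. Localization has since been proved for convex $V$ with $V''>0$ almost everywhere [7], for smooth convex $V$ with superquadratic power growth [8], and for $V'(r)\ge\min(\epsilon r,(1+\epsilon)/r)$ [9]. Poincaré inequalities and scaling limits are known under conditions that include $V'(r)\ge\alpha r$ [10].

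All these hypotheses exclude the tether, which in that literature is called the hammock potential. For scalar tethers one knows strict convexity of the surface tension without a quantitative bound [11], delocalization in two dimensions [12], and rarity of nearly taut bonds [13]. A recent preprint obtains the scaling limit on the triangular lattice [14]. We know of no earlier proof of localization on $\mathbb Z^3$, or of a comparison with conductivity that is uniform in the topology.

Here we prove both, for displacements with any number of components. Section II states the results and derives the upper bound on the free energy. Section III proves the fluctuation bound and the lower bound. It uses the recently established Kannan–Lovász–Simonovits (KLS) inequality [15] and a local estimate proved in the appendix. Section IV treats percolation networks, and Section V discusses what remains open.

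## II. Elasticity of systems of convex springs: exact bounds

### A. Description of the system

Atoms move in $\mathbb R^D$, and we set $kT=1$. The spring energy $V:\mathbb R^D\to[0,\infty]$ is convex, radial, finite near the origin and not identically zero, with $V(0)=0$. The unit of length is $\ell=\sup\{r:V(r)\le1\}$. For one result we also assume that
$$V(r)\ge ar^2-1/a\quad\text{for some }a>0.\tag{1}$$
Tethers, finitely extensible convex springs and quartic springs of any strength satisfy (1).

The network is finite and has internal atoms and fixed surface atoms. Free clusters form an ideal gas [2] and are omitted. We identify all surface atoms with one node $o$. The resulting graph must be connected and simple, and each internal atom has at most $\Delta$ bonds.

Bond $e$ has energy $V_e=k_eV$ with $1\le k_e\le\Delta$. The multiplicity $k_e$ lets an atom be bonded to several surface atoms at a common position. Bonds from one atom to surface atoms at different positions are excluded. For each bond we choose an internal end $u(e)$. Paths may end at $o$ but may not pass through it, and graph distances refer to such paths.

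Let $x_v$ be the displacement of atom $v$ from a reference position, with $x_o=0$. The vector of the bond $e=(u,v)$ is
$$\xi_e=(\nabla x)_e+A_e,\qquad(\nabla x)_e=x_u-x_v,$$
where $A_e$ is its reference value. The deformation is encoded in $A$, which may be arbitrary. Define
$$Z(A)=\int e^{-\sum_eV_e(\xi_e)}dx,\qquad F(A)=-\ln\frac{Z(A)}{Z(0)},\qquad\mathcal E(A)=\min_x|\nabla x+A|^2.$$
Here $|A|^2=\sum_e|A_e|^2$, and we write $\|A\|_\infty=\max_e|A_e|$. Thermal averages are denoted by $\langle\cdot\rangle_A$. Adding a gradient to $A$ changes neither $F$ nor $\mathcal E$.

The quantity $\mathcal E$ is the power dissipated in unit resistors, summed over the $D$ Cartesian components. If a matrix $M$ deforms the surface homogeneously, $\mathcal E$ is the volume times ${\rm tr}(M\Sigma M^t)$, where $\Sigma$ is the conductivity tensor. For identical Gaussian springs $F$ is exactly proportional to $\mathcal E$ [2].

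### B. Elasticity of the system

Below, $c$ and $C$ denote positive constants that depend only on $D$ and $\Delta$. Subscripts indicate further dependence.

**Theorem.**

*(i) If $\|A\|_\infty\le c$, then $F(A)\le C|A|^2$.*

*(ii) At $A=0$, every smooth function $\varphi$ of the bond vectors with bounded gradient obeys*
$${\rm Var}\,\varphi\le C\Big\langle\sum_e|\partial\varphi/\partial\xi_e|^2\Big\rangle_0 .$$
*In particular $\langle|x_v|^2\rangle_0\le C\mathcal R(v)$, where $\mathcal R(v)$ is the resistance between $v$ and the surface.*

*(iii) If (1) holds, then $F(A)\ge c_a\,\mathcal E(A)/(1+\|A\|_\infty)$ for every $A$.*

Choose the reference positions to solve Kirchhoff's equations, so that $|A|^2=\mathcal E(A)$. If no bond of this solution is longer than $c$, then (i) and (iii) give
$$c_a\,\mathcal E\le F\le C\,\mathcal E.\tag{2}$$
For finite subsets of $\mathbb Z^d$ with $d\ge3$, the resistance $\mathcal R(v)$ is uniformly bounded. Thus (ii), with $D=1$, gives localization for every even convex potential.

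### C. Tools from convexity

*It suffices to treat smooth springs.* Replace $V$ by $\inf_\eta[V(\eta)+n|\xi-\eta|^2]$ and mollify it radially on the scale $n^{-2}$. Subtract its value at zero and rescale so that $V(1)=1$. As $n\to\infty$, these convex potentials converge almost everywhere to the original one. They satisfy (1) with $a/2$ for large $n$ if the original satisfies (1). By convexity,
$$V(r)\le r\quad(r\le1),\qquad V(r)\ge r\quad(r\ge1).\tag{3}$$
Dominated convergence therefore carries all three assertions to the limit. From now on $V$ is such a smooth potential. No constant will depend on bounds for its derivatives.

We use the following known results.

1. Marginals of log-concave functions are log-concave (Prékopa [16]). In particular $F$, which is even, is convex.

2. If a log-concave probability measure gives mass at least $2/3$ to a ball of radius $\rho$, its covariance is at most a universal constant times $\rho^2$ (Borell [16]).

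3. Let $C_P$ be the best constant in ${\rm Var}\,\varphi\le C_P\langle|\partial\varphi|^2\rangle$. There is a universal $C_0\ge1$ such that every log-concave probability measure, in any dimension, obeys the KLS inequality [15]
$$C_P\le C_0\|{\rm Cov}\|_{\rm op}.\tag{4}$$

4. For a smooth probability density $e^{-H}$, let $\mathcal L\varphi=e^H\partial\cdot(e^{-H}\partial\varphi)$. The functions $\mathcal L\varphi$ with $\varphi\in C_c^\infty$ are dense among the square-integrable functions of zero mean, because $\mathcal L$ is essentially self-adjoint and annihilates only constants. They satisfy Bochner's identity,
$$\langle(\mathcal L\varphi)^2\rangle=\langle|\partial^2\varphi|^2+\partial\varphi\cdot H''\partial\varphi\rangle.\tag{5}$$

### D. Statistics of the bonds

*Offsets can be removed at a bounded cost per factor.* Let $G(z)$ be a product of even log-concave functions of affine functions of $z$. Let $y_1,\dots,y_n$ be affine functions of $z$, each with at most $C$ components. A superscript $0$ means that all constant terms are deleted. Then
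$$\int G\prod_ie^{-c|y_i|}\,dz\le C^n\int G^0\prod_i\mathbf 1\{|y_i^0|\le\tfrac14\}\,dz.\tag{6}$$

To see this, bound $e^{-c|y|}$ by a sum of indicators of balls of radius $1/4$, with summable coefficients, and expand the product. Each resulting integral is an even log-concave function of all its offsets jointly, including the centers of the balls. It is therefore largest when they all vanish.

*Bond averages are bounded by a product.* There is an integer $m=m(\Delta)$ such that, for any radial functions $g_e\ge0$,
$$\Big\langle e^{\sum_eg_e(\xi_e)}\Big\rangle_A\le e^{F(A)}\prod_e\Big[1+C\int(e^{mg_e}-1)e^{-V/2}d\xi\Big].\tag{7}$$
This plays the role of the rarity estimates of [12,13], and it also applies to a deformed network.

Take a set $I$ of bonds whose atoms $u(e)$ are distinct and non-adjacent, and radial functions $\phi_e\ge0$. In $Z(A)\langle\prod_{e\in I}\phi_e\rangle_A$, integrate over these atoms first, as in the decimation of [17]. Orient the bonds at $u(e)$ alike, and let $y$ list their differences from $\xi_e$. By (3), the integral over $x_{u(e)}$ is at most
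$$Ce^{-c|y|}\int\phi_e\,e^{-V/2}d\xi.$$
The same integral without $\phi_e$ is at least $c$ when $|y|\le1/4$. Hence (6) gives
$$Z(A)\Big\langle\prod_{e\in I}\phi_e\Big\rangle_A\le Z(0)\prod_{e\in I}C\int\phi_e\,e^{-V/2}d\xi .$$
Now divide all bonds into $m$ sets of this kind and apply Hölder's inequality. Expanding $e^{mg_e}=1+\phi_e$ within each set proves (7).

### E. The upper bound

*Displacing a bond by $A_e$ costs at most $C|A_e|^2$, even at a hard wall.* Divide the bonds into a bounded number $m'$ of classes, within which the atoms $u(e)$ are at least four steps apart. If $A^{(k)}$ is the restriction of $A$ to a class, convexity gives $F(A)\le\frac1{m'}\sum_kF(m'A^{(k)})$. We may therefore assume that $A$ is supported on one class.

For $e$ in this class, let the block $B$ consist of $u=u(e)$ and its internal neighbors. Write the gradients of the bonds touching $B$ as $z+y$. Here $z$ lies in the subspace swept out by moving $B$, and $y$ is orthogonal to it and depends only on the other atoms. Let $W(y;b)$ be the weight of these bonds, integrated over the atoms of $B$, when $e$ has offset $b$. Only finitely many block geometries occur, and $W(y;0)\ge c$ for $|y|\le1/4$.

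Let $\partial_f$ denote differentiation with respect to an offset on bond $f$, in a fixed direction. Orient the bonds at $u$ alike. Shifting the integration variable $x_u$ shows that
$$\partial_e^2W=-\sum_{f\ni u,\ f\ne e}\partial_e\partial_fW.$$
Since the graph is simple, at least one of $e$ and $f$ has a second internal end. Thus $\xi_e$ and $\xi_f$ can both be used as integration variables. Each of their weights is differentiated only once, and a radial integration by parts using (3) gives $\int|\partial e^{-V_f}|\,e^{|\xi|/2}d\xi\le C$. The remaining factors are bounded by $Ce^{-(|y|+|z|)/4}$. Consequently, for all $b$,
$$|\partial_e^2W(y;b)|\le\omega(y):=Ce^{-|y|/4}.$$

Write $W=W(y;0)$ and $\delta=|A_e|^2\omega(y)$. A nonnegative function whose second derivative is bounded by $\omega$ obeys $|\partial_eW|^2\le2\omega W$. For $W\ge3\delta$, Taylor's formula then gives
$$W(y;A_e)W(y;-A_e)\ge(W-\delta/2)^2-2\delta W\ge(W-3\delta)^2 .$$
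In all cases, therefore,
$$\widetilde W(y):=\sqrt{W(y;A_e)W(y;-A_e)}\ \ge\ W-3|A_e|^2\omega(y).\tag{8}$$

Pairing opposite shifts is a familiar Mermin–Wagner device [12]. What we need here is that $\widetilde W$ is even and log-concave. Since $Z(A)=Z(-A)$, the Cauchy–Schwarz inequality bounds $Z(A)$ below by the integral obtained from $Z(0)$ on replacing each $W$ by $\widetilde W$.

Make these replacements one at a time. At every step all other factors are even and log-concave. By (6), the integral containing $\omega$ is then at most $C$ times the one containing $W$. Equation (8) gives
$$Z(A)\ge Z(0)\prod_e(1-C|A_e|^2),$$
which proves (i).

## III. Stiffness of systems of convex springs

The curvature $V''$ may vanish on almost every bond of a typical configuration. We show that a bond nevertheless feels this curvature unless its surroundings are unusually taut. The KLS inequality then absorbs the exceptional configurations.

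### A. Taut paths

For small $\epsilon$, define $r_\epsilon$ by $V(r_\epsilon)=\epsilon^{-2}$, so that $1\le r_\epsilon\le\epsilon^{-2}$. Choose a smooth convex radial function $\tau\ge0$ that vanishes for $r\le(1-2\epsilon)r_\epsilon$ and equals $1$ at $r=(1-\epsilon)r_\epsilon$. Let its slope be at most $2/(\epsilon r_\epsilon)$, and constant for large $r$. We call a bond *slack* if $\tau(\xi_e)\le1$. Convexity gives
$$|\xi|\le\epsilon^{-2}\,[1+\tau(\xi)].\tag{9}$$

Put $\beta=2\ln(4\Delta)$. For small $\epsilon$,
$$\int(e^{m\beta\tau}-1)e^{-V/2}d\xi\le C\epsilon.$$
Indeed, $\tau\le4$ in the shell $(1-2\epsilon)r_\epsilon\le r\le r_\epsilon$, which contributes at most $C\epsilon r_\epsilon^De^{-r_\epsilon/4}$. Outside the shell $V(r)\ge\epsilon^{-2}r/r_\epsilon$. There $\tau\le2\epsilon V$, and the contribution is at most $Ce^{-1/(8\epsilon^2)}$. We fix $\epsilon=\epsilon(D,\Delta)$ so that the bracket in (7) is at most $2$ when $g_e=\beta\tau$.

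Given a range $R$, define
$$\psi_e=\frac1\beta\ln\sum_\gamma\exp\Big[\beta\sum_{f\in\gamma}\big(\tau(\xi_f)-\tfrac12\big)\Big].\tag{10}$$
The sum runs over self-avoiding paths from $u(e)$ with at most $R$ bonds, including the empty path. The function $\psi_e$ is nonnegative, even, convex and Lipschitz.

*Taut paths must be paid for in free energy.* Let the atoms $u(e)$, $e\in I$, be more than $2R$ steps apart. Their paths share no bonds, so (7) gives
$$\Big\langle e^{\beta\sum_{e\in I}\psi_e}\Big\rangle_A\le e^{F(A)}\Big[\sum_{n\ge0}(2\Delta e^{-\beta/2})^n\Big]^{|I|}=e^{F(A)}2^{|I|}.$$
Divide the bonds with $\langle\psi_e\rangle_A>1$ into $C_R$ such sets and apply Jensen's inequality to each. This gives
$$\sum_e(\langle\psi_e\rangle_A-1)_+\le C_RF(A).\tag{11}$$
In particular $\langle\psi_e\rangle_0\le1$.

Under (1) we may also use (7) with $g_e=a|\xi_e|^2/(4m)$ on any set of bonds. The same argument gives $\sum_e(\langle|\xi_e|^2\rangle_A-C_a)_+\le C_aF(A)$. Hence there is a number $\theta_a\ge1$, *independent of $R$*, such that
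$$\sum_e\big(\langle\psi_e+|\xi_e|^2\rangle_A-\theta_a\big)_+\le C_{a,R}F(A).\tag{12}$$

### B. Fluctuations of the network

Introduce the auxiliary convex energies
$$H_\kappa(\xi)=\sum_eV_e(\xi_e)+\sum_e\kappa_e\big(\psi_e+|\xi_e|^2\big),\qquad0\le\kappa_e\le1.$$
Let $\mathcal X$ be the space of gradients $\nabla x$, with the Euclidean norm of the bond vectors. In this subsection $\|A\|_\infty\le1/8$, averages use the weight $e^{-H_\kappa}$ on $A+\mathcal X$, and $\partial$ is the derivative along $\mathcal X$.

For a field $U=(U_e(\xi))$ of bond vectors, smooth and bounded together with its derivatives, put
$$\mathcal Q(U)=\big\langle|\partial U|^2+U\cdot H_\kappa''U\big\rangle,$$
where $H_\kappa''$ is the Hessian in all the bond vectors. Since each $\psi_e$ is convex,
$$\mathcal Q(U)\ge\sum_e\big\langle|\partial U_e|^2+U_e\cdot V''(\xi_e)U_e+2\kappa_e|U_e|^2\big\rangle.\tag{13}$$

*A bond with untaut surroundings feels the curvature of its spring.* The appendix proves the following statement. For every integer $K\ge1$ there are a range $R=R(K)$, to be used in (10), and a constant $C_K$ with this property. Let $\pi$ be the conditional law of the internal atoms at distance less than $R$ from $u(e)$, given all the others. If $\pi(\psi_e\le K)\ge2/3$, then every smooth $\mathbb R^D$-valued function $g$ obeys
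$$\pi(|g|^2)\le C_K\,\pi\big(|\partial g|^2+g\cdot V''(\xi_e)g\big).\tag{14}$$

*The local estimate implies a global one.* For every $\theta\ge1$ there are $R$ and $C_\theta$ such that, if each bond satisfies
$$\kappa_e=1\quad\text{or}\quad\langle\psi_e\rangle\le\theta,\tag{15}$$
then
$$C_P\le C_\theta\qquad\text{and}\qquad|\langle U\rangle|^2\le C_\theta\,\mathcal Q(U)\ \text{ for all }U.\tag{16}$$

To prove this, choose $K$ so that $q:=3\theta/K\le1/(16C_0)$, and take $R=R(K)$. Suppose that $\langle\psi_e\rangle\le\theta$, and let $\mathcal G$ be the event $\pi(\psi_e\le K)\ge2/3$. Markov's inequality, used twice, gives ${\rm Prob}(\mathcal G^c)\le q$. We have
$${\rm Prob}(\mathcal G)\,\langle U_e\rangle=\langle U_e\mathbf 1_{\mathcal G}\rangle+\big\langle(U_e-\langle U_e\rangle)\mathbf 1_{\mathcal G^c}\big\rangle .$$
The Cauchy–Schwarz inequality and the definition of $C_P$ then give
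$$|\langle U_e\rangle|^2\le8\langle|U_e|^2\mathbf 1_{\mathcal G}\rangle+8qC_P\langle|\partial U_e|^2\rangle .$$
The first term is bounded by (14). Bonds with $\kappa_e=1$ are controlled directly by the last term of (13). Summing over the bonds and enlarging $C_K$, we obtain
$$|\langle U\rangle|^2\le\Gamma\,\mathcal Q(U),\qquad\Gamma=C_K+8qC_P.\tag{17}$$

Now take $U=\partial\varphi$ and a unit vector $J\in\mathcal X$. Integration by parts, (17) and (5) give
$$|{\rm Cov}(J\cdot\xi,\mathcal L\varphi)|=|J\cdot\langle\partial\varphi\rangle|\le\Gamma^{1/2}\langle(\mathcal L\varphi)^2\rangle^{1/2}.$$
By density, ${\rm Var}(J\cdot\xi)\le\Gamma$. The KLS inequality (4) closes the estimate:
$$C_P\le C_0\Gamma\le C_0C_K+\tfrac12C_P .$$
The constant $C_P$ is finite, again by (4). Hence $C_P\le2C_0C_K$ and $\Gamma\le2C_K$, which proves (16).

Using the derivative term of $\mathcal Q$ to compensate for vanishing curvature is a static counterpart of the moderated environments of [18,8]. Applying a Poincaré inequality inside Bochner's identity is also central to [19].

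For $A=0$ and $\kappa=0$, Eq. (11) gives (15) with $\theta=1$. This proves the variance inequality in (ii). Each component of $x_v$ has zero mean and equals the corresponding component of $\sum_ej_e\xi_e$, where $j$ is the unit electric current from $v$ to $o$. Since $\sum_ej_e^2=\mathcal R(v)$, the rest of (ii) follows.

### C. The lower bound at finite stretch

In a stretched network some regions may be persistently taut, so (15) can fail at $\kappa=0$. We let a variational principle choose which bonds to stiffen.

*The optimally stiffened network has uniform curvature.* Let $\|A\|_\infty\le1/8$. Take $\theta=\theta_a$ from (12), and then take $R$ as required for (16). Define
$$\Phi(s,\kappa)=-\ln\frac{\int e^{-H_\kappa(\nabla x+sA)}dx}{Z(0)},\qquad\Psi(s)=\max_{0\le\kappa_e\le1}\Big[\Phi(s,\kappa)-\theta\sum_e\kappa_e\Big].$$
We have $\partial\Phi/\partial\kappa_e=\langle\psi_e+|\xi_e|^2\rangle$. At a maximizer this derivative is at most $\theta$ whenever $\kappa_e<1$. Thus every maximizer satisfies (15).

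At fixed $\kappa$,
$$\frac{\partial^2\Phi}{\partial s^2}=\langle A\cdot H_\kappa''A\rangle-{\rm Var}(A\cdot H_\kappa')=\inf_{\varphi\in C_c^\infty}\mathcal Q(A-\partial\varphi).\tag{18}$$
This is the Helffer–Sjöstrand formula [6]. It follows from (5) and the identity ${\rm Var}\,h=\sup_\varphi[2\langle\partial h\cdot\partial\varphi\rangle-\langle(\mathcal L\varphi)^2\rangle]$, applied to $h=A\cdot H_\kappa'$.

The mean of $A-\partial\varphi$ lies in $A+\mathcal X$, so its squared norm is at least $\mathcal E(A)$. By (16), the curvature (18) at a maximizer is at least $\mathcal E(A)/C_\theta$.

At every $s\in(-1,1)$, the continuous function $\Psi$ is therefore touched from below by a smooth function with at least this curvature. It follows that $\Psi(s)-s^2\mathcal E(A)/(2C_\theta)$ is convex. It is also even, and $\Psi(0)\ge\Phi(0,0)=0$. Hence
$$\Psi(1)\ge\mathcal E(A)/(2C_\theta).$$

*The stiffening raises the free energy by at most a constant factor.* Jensen's inequality gives
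$$\Phi(1,\kappa)\le F(A)+\sum_e\kappa_e\langle\psi_e+|\xi_e|^2\rangle_A,$$
with averages taken in the original network. By (12), $\Psi(1)\le C_aF(A)$. Thus $F(A)\ge c_a\mathcal E(A)$ when $\|A\|_\infty\le1/8$.

For larger $A$, put $s=8\|A\|_\infty$ and use $F(A)\ge sF(A/s)$, which follows from convexity. This completes the proof of (iii).

## IV. Elasticity of phantom percolation networks

### A. The percolation model

Let $D=d\ge2$ and assume (1). Each bond of $\mathbb Z^d$ in a cube of side $L$ is present with probability $p$. A site $z$ on a face of the cube is fixed at $Mz$. An internal atom with several bonds to the surface keeps one of them, chosen at random. We write $|M|^2={\rm tr}\,M^tM$.

The conductivity is defined by the standard subadditive limit
$$L^{-d}\,\overline{\mathcal E_{\rm full}}\to\Sigma(p)|M|^2.$$
The bar denotes the disorder average, and $\mathcal E_{\rm full}$ includes the discarded surface bonds. A discarded bond vector differs from a retained one by at most $2|M|$, so
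$$\mathcal E\le\mathcal E_{\rm full}\le C\mathcal E+C|M|^2L^{d-1}.$$

By (i), the convex functions $L^{-d}\overline F$ are uniformly bounded for $|M|<c$. Let $\mathcal F(M)$ be any subsequential limit. It is convex, invariant under rotations of space, and has cubic symmetry.

### B. Elasticity of percolation networks

*The free energy density is comparable to the conductivity, uniformly in $p$.* Whenever $\Sigma(p)>0$, there is an $M_*(p)>0$ such that
$$\mathcal F(M)\ge c_a\Sigma(p)|M|^2\quad(|M|<c),\qquad\mathcal F(M)\le C\Sigma(p)|M|^2\quad(|M|\le M_*(p)).\tag{19}$$

The first inequality is (iii). For the second, tile the sample with cubes of side $n$ and solve Kirchhoff's equations in each cube with affine boundary values. This changes $A$ by a gradient. The new $A$ has $\|A\|_\infty\le Cn^{d/2}|M|$, because the energy of each cube is at most $Cn^d|M|^2$. For large $n=n(p)$ and $L\to\infty$, its mean energy density is at most $2\Sigma(p)|M|^2$. Part (i) now applies with $M_*=cn^{-d/2}$.

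*The tension and the shear modulus scale like the conductivity.* Take the reference state $M=\lambda I$, so that $\lambda$ is the lattice spacing. The tension is
$$-P=\frac{\lambda^{1-d}}d\,\frac{d\mathcal F(\lambda I)}{d\lambda},$$
where either one-sided derivative may be used. By convexity, the derivative lies between $\mathcal F(\lambda I)/\lambda$ and $\mathcal F(2\lambda I)/\lambda$.

For a simple shear $M_\gamma=\lambda(I+\gamma\,e_1\otimes e_2)$ with $0<\gamma\le1$, define the modulus
$$\mu_\gamma=\frac{2\,[\mathcal F(M_\gamma)-\mathcal F(\lambda I)]}{\gamma^2\lambda^d}.$$
Rotation invariance lets us replace $M_\gamma$ by $S=(M_\gamma^tM_\gamma)^{1/2}$, whose trace is $\lambda(d-2+\sqrt{4+\gamma^2})$. Averaging $S$ over the cubic group gives $\mathcal F(S)\ge\mathcal F(I\,{\rm tr}S/d)$. A further use of convexity gives
$$\mu_\gamma\ge\frac{2\,(-P)}{2+\sqrt{4+\gamma^2}}\ge\frac{-P}3 .$$

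Combining these estimates with (19), we find for $\lambda\le cM_*(p)$ that
$$c_a\Sigma\le\lambda^{d-2}(-P)\le C\Sigma,\qquad c_a\Sigma\le\lambda^{d-2}\mu_\gamma\le C\gamma^{-2}\Sigma.\tag{20}$$
The constants do not depend on $p$. Thus $f=t$ for the small-stretch modulus at any fixed shear $\gamma$, in every dimension $d\ge2$. The comparison (20) holds whether or not $\Sigma$ follows a power law.

*At fixed stretch, $f\le t$.* The lower bounds in (20) hold for all $\lambda<c$, independently of $p$ and $\gamma$.

If $V''$ is bounded above, the first equality in (18) gives $F\le\frac12\|V''\|_\infty\mathcal E$ for every deformation. Then $f=t$ at fixed stretch as well. An example is a Hookean cable that goes slack below its natural length.

For tethers, the upper bound requires a moderate load. Consider a network between two terminals at least three steps apart, with conductance $G$, held at separation $r$. No bond carries more than the total current, so the Kirchhoff solution has $\|A\|_\infty\le Gr$. By (2),
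$$c_a\,Gr^2\le F\le C\,Gr^2\qquad\text{whenever }Gr\le c.$$
If one assumes the usual scaling $G\sim L^{d-2-t/\nu}$ at $p_c$, where $\nu$ is the correlation length exponent, then $r\sim L$ gives $Gr\sim L^{d-1-t/\nu}$. With the exponent values used in [2], the condition holds at large $L$ for $d\ge3$ and fails slowly for $d=2$. This is the distinction that Farago and Kantor found perturbatively.

## V. Summary and Discussion

The Gaussian correspondence between elasticity and conductivity extends, up to constant factors, to convex springs of any strength on networks of bounded coordination. It includes tethers, for which no expansion about a Gaussian network is available. It yields the equality of the rigidity and conductivity exponents at small stretch, and localization on $\mathbb Z^d$, $d\ge3$, for all even convex potentials.

Parts (ii) and (iii) of the theorem rely on the KLS inequality, whose proofs are recent preprints [15]. Part (i) does not. The bound on the coordination number cannot be dropped. In a complete graph of $N$ scalar tethers the relative displacements remain of order one, while the resistance is $2/N$.

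We have not proved $f\ge t$ for tethers when $p\to p_c$ at fixed stretch. Our upper bound on the shear modulus concerns finite rather than infinitesimal shear. The exponent $g$ of the elastic constants in [2] is not determined by these bounds. Springs that resist compression below a nonzero rest length are not convex in the bond vector and require a different argument.

## Appendix: The local inequality

We prove (14). Write $u=u(e)$, and let $B$ be the set of internal atoms at distance less than $R$ from $u$. Let $N$ consist of $u$ and its internal neighbors. We regard $H=H_\kappa$ as a function of $x_B\in\mathbb R^{n_B}$, where $n_B=D|B|$.

For an integer $k\ge1$, let $n(k)$ be the least integer such that
$$\sum_{1\le i\le n(k)/2-k}\frac{\epsilon^3}{2(2i+3k)}\ge2.$$
It exists because the harmonic series diverges. We take $R=n(2K+n(K))$.

Let $\mathcal S=\{\psi_e\le K\}$, so that $\pi(\mathcal S)\ge2/3$. On $\mathcal S$, every self-avoiding path from $u$ with $j\le R$ bonds has $\sum\tau\le j/2+K$. Using (9) and $\|A\|_\infty\le1/8$, we see that along such a path
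$$\#\{\text{slack bonds}\}\ge j/2-K,\qquad\sum_f|(\nabla x)_f|\le2\epsilon^{-2}(j+K).\tag{A1}$$

Every bond touching $B$ lies on one of these paths, and $B$ is attached to a fixed atom. Thus $\mathcal S$ has diameter at most $C_K$. Borell's lemma and (4) give
$${\rm Var}_\pi\,g\le C_K\,\pi(|\partial g|^2).\tag{A2}$$
Here we used $|\partial g/\partial x_B|^2\le2\Delta|\partial g|^2$.

*There is a configuration of low energy in $\mathcal S$.* Dilating by a factor $2$ about the minimum of the convex function $H$ gives $\pi(e^{(H-\min H)/2})\le2^{n_B}$. By Markov's inequality, some $x^*\in\mathcal S$ has $H(x^*)\le\min H+C_K$.

*This configuration can be flattened near $e$ at bounded cost.* We choose a center $x^c$ and an integer $k$ as follows:

- If ${\rm dist}(u,o)>n(K)$, put $x^c=x_u^*$ and $k=K$.
- Otherwise put $x^c=0$ and $k=2K+n(K)$.

In both cases $n(k)\le R$. By (A1), atoms within distance $R$ obey
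$$|x_z^*-x^c|\le2\epsilon^{-2}\,[{\rm dist}(u,z)+k].\tag{A3}$$

For a bond $f$ between internal atoms, let $d_f$ be the larger of the distances of its ends from $u$. Give $f$ the length $\epsilon^3/[2(d_f+k)]$ if it is slack in $x^*$, and length zero otherwise. Let $\rho(z)$ be the least total length of a path from $u$ to $z$, or infinity if there is none. Define
$$\chi_z=\min\{1,(\rho(z)-1)_+\},\qquad\tilde x_z=x^c+\chi_z(x_z^*-x^c).$$

Within two steps of $u$ we have $\chi=0$. By (A1), the $i$th slack bond of a path occurs among its first $2(i+K)$ bonds, provided that the path has that many and $2(i+K)\le R$. The definition of $n(k)$ then gives $\chi=1$ at all distances at least $n(k)$. Hence $\tilde x=x^*$ outside $B$, and $\nabla\tilde x=0$ on every bond touching $N$.

For a bond $f=(z,z')$ between internal atoms,
$$\tilde\xi_f=\chi_z\xi_f^*+(1-\chi_z)A_f+(\chi_z-\chi_{z'})(x_{z'}^*-x^c).$$
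There are three cases.

- If $f$ is not slack, the last term vanishes. Convexity gives $V_f(\tilde\xi_f)\le V_f(\xi_f^*)+\Delta$.
- If $f$ is slack, the last term is at most $\epsilon$ by (A3). Then $|\tilde\xi_f|\le r_\epsilon$ and $V_f(\tilde\xi_f)\le\Delta\epsilon^{-2}$.
- A bond to $o$ is unchanged for the first choice of $x^c$. For the second choice, the formula holds without its last term, and convexity again applies.

At most $C_K$ of the auxiliary terms in $H_\kappa$ depend on $x_B$. Each changes by at most $C_K$, because the functions $\psi$ are Lipschitz and the bonds touching $B$ have bounded length. Therefore $H(\tilde x)\le\min H+C_K$.

*Nearly flat configurations have probability bounded below.* Let $\mathcal C$ be the event that $|\xi_f|\le1/4$ for every bond touching $N$. At $\tilde x$ these bonds have length at most $1/8$. For a small $\eta=c_K$, the set $(1-\eta)\tilde x+\eta\mathcal S$ therefore lies in $\mathcal C$. Convexity gives $H((1-\eta)\tilde x+\eta x)\le H(x)+C_K$, so
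$$\pi(\mathcal C)\ge\eta^{n_B}e^{-C_K}\pi(\mathcal S)\ge c_K.\tag{A4}$$

*From a nearly flat configuration, $e$ can be stretched before any other bond.* Write $e=(u,v)$. There is a scalar function $h$, supported in $N$, with $(\nabla h)_e=1$ and $|(\nabla h)_f|\le1/2$ for $f\ne e$. If $v$ is internal, take $h_u=1/2$ and $h_v=-1/2$. If $v=o$, take $h_u=1$ and $h=1/2$ on the other neighbors of $u$, all of which are internal.

Slice the configuration space into the $D$-dimensional planes $\{x+hb:b\in\mathbb R^D\}$, each parametrized by $\xi_e$. Consider a plane that meets $\mathcal C$. Throughout its ball $\mathcal B=\{|\xi_e|\le1\}$, the other bonds touching $N$ have length at most $\frac14+\frac58<1$. By (3), $H$ varies by at most $C_K$ on $\mathcal B$.

On this ball we claim that
$$\int_{\mathcal B}|g|^2\le C\int_{\mathcal B}\big(|\partial g|^2+g\cdot V''g\big),\tag{A5}$$
where the derivatives are with respect to $\xi_e$. Let $Y(\xi)=\min\{V'(|\xi|),1\}\,\xi/|\xi|$, and let $Y'$ be its Jacobian matrix. Then $|Y|\le1$ and $0\le Y'\le V''$. Since $V'(1)\ge1$, the field $Y$ is the unit normal on the boundary of $\mathcal B$. Thus $\int_{\mathcal B}Y'=|\mathcal B|\,I$.

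If $\bar g$ is the average of $g$ over $\mathcal B$, it follows that
$$|\mathcal B|\,\bar g=\int_{\mathcal B}Y'g-\int_{\mathcal B}Y'(g-\bar g).$$
By Cauchy–Schwarz, the square of the first integral is at most $|\mathcal B|\int g\cdot V''g$. In the second we integrate by parts and use $|Y|\le1$. The trace and Poincaré inequalities of the ball bound its square by $C\int|\partial g|^2$. This bounds $|\bar g|^2$, and the Poincaré inequality of the ball gives (A5).

Integrating (A5) over the planes that meet $\mathcal C$, we obtain
$$\pi(|g|^2\mathbf 1_{\mathcal C})\le C_K\,\pi\big(|\partial g|^2+g\cdot V''(\xi_e)g\big).\tag{A6}$$
Finally,
$$\pi(\mathcal C)\,|\pi(g)|^2\le2\pi(|g|^2\mathbf 1_{\mathcal C})+2\,{\rm Var}_\pi\,g.$$
Together with (A2), (A4) and (A6), this proves (14).
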